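\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{scope}{Conventions and scope}
\numberwithin{equation}{section}

\newcommand{\Dsg}{D_{\operatorname{sg}}}
\newcommand{\Dbig}{D'_{\operatorname{sg}}}
\newcommand{\Db}{D^b_{\operatorname{coh}}}
\newcommand{\Dm}{D^-_{\operatorname{coh}}}
\newcommand{\Dqc}{D_{\operatorname{qc}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
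\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Kinf}{\mathrm{K}^{\mathrm{inf}}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lct}{lct}

\title[Rational singularities and Rouquier dimension]{Rational singularities and \\ the dimension of the singularity category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singularity category of a quasi-projective complex variety of dimension $d\geq 2$ with rational singularities has Rouquier dimension at most $d-2$. The bound is optimal, and among Cohen--Macaulay varieties it characterizes rational singularities. The proof is a descent argument in which no cones are lost, and the generator is obtained from Goodwillie's theorem on the K-theory of nilpotent thickenings.
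\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note concerns the number of cones needed to generate the \emph{singularity category} $\Dsg(X)=\Db(X)/\Perf(X)$ of \cite{Buc21,Orl04}. For a complex variety this number, the \emph{Rouquier dimension}, is finite \cite{Rou08}. De Deyn, Lank and Manali Rahul \cite{DLM25} showed that its finiteness is a Zariski local property of separated Noetherian schemes. Such descent arguments multiply the number of cones at each step, so they say little about its actual value. Our main result is a sharp bound for rational singularities.

\begin{introthm}[Theorem~\ref{thm:main}]\label{thm:A}
Let $X$ be a quasi-projective complex variety of dimension $d\geq 2$ with rational singularities. Then
\[
\dim \Dsg(X)\leq d-2 .
\]
\end{introthm}

The variety need not be affine or Gorenstein, and its singularities need not be isolated. Equality holds whenever $X$ is singular in codimension two (Corollary~\ref{cor:sing}). A much easier argument with ghost maps gives a converse, and so a characterization.

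\begin{introthm}[Theorem~\ref{thm:iff}]\label{thm:B}
A quasi-projective Cohen--Macaulay complex variety $X$ of dimension $d\geq2$ has rational singularities if and only if $\dim\Dsg(X)\leq d-2$.
\end{introthm}

It follows that a projective Fourier--Mukai partner of a projective variety with rational singularities again has rational singularities (Corollary~\ref{cor:FM}). We also find $\dim\Dsg$ exactly for affine hypersurfaces whose singularities are not rational (Corollary~\ref{cor:hyp}).

The model for these statements is the theory of surfaces. A complete normal surface singularity over $\bC$ is rational exactly when the syzygies of its maximal Cohen--Macaulay modules have only finitely many indecomposable summands \cite{IW10,DITV15}. In the Gorenstein case this is the classical description of the ADE singularities by finite representation type. Finiteness almost always fails in higher dimension, and Theorem~\ref{thm:B} shows what replaces it.

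The general upper bounds for $\dim\Dsg$ in \cite{BFK12,DT15,DM24} depend on invariants of the singularity, such as the Loewy length of the quotient by the Jacobian ideal. Closest to Theorem~\ref{thm:A} is the work of Hara \cite{Har16}, who gives a bound for rational singularities depending only on $d$. Pushing forward from a resolution and using \cite[Proposition 7.9]{Rou08} yields $2d$. Even Orlov's conjecture on smooth varieties \cite{Orl09} would only improve this to $d$, which is also the value in Olander's theorem for countably many generators \cite{Ola23}.

The proof rests on three observations.
\begin{itemize}
\item Rationality provides a ramified cover $\pi\colon Y\to X$, with $Y$ smooth, for which $\cO_X\to\pi_*\cO_Y(F)$ splits. Here $F$ is a divisor whose support contains the preimage of the singular locus. This imitates the splittings by which Hochster and Huneke define strong $F$-regularity.
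\item If $Y$ is defined over $\bQ$, then for every $e$ the natural transformation given by $\cO_Y\to\cO_{eF}(F)$ factors through the derived category of a projective space of the same dimension as $Y$. This is the heart of the paper (Theorem~\ref{thm:factor}).
\item Modulo perfect complexes, a factorization through an algebra of global dimension $d$ costs only $d-2$ cones. The same saving of two appears in Rouquier's comparison of stable categories with representation dimension \cite{Rou06}.
\end{itemize}
For the second point we realize a Hochschild class as the trace of a twisted endomorphism, using Goodwillie's theorem \cite{Goo86}. The idea of reaching cohomology classes through infinitesimal K-theory goes back to Bloch; see \cite{GG05}. The link between nilpotent endomorphisms and Hochschild homology is studied in \cite{CHWW10}.

Section~\ref{sec:recol} collects elementary facts about singularity categories. The trace is constructed in Section~\ref{sec:traces} and turned into a factorization in Section~\ref{sec:factor}. Section~\ref{sec:fibres} allows us to pass from $\bQ$ to $\bC$. Theorem~\ref{thm:A} is proved in Section~\ref{sec:descent}, and Section~\ref{sec:compl} contains the converse and the applications.

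\begin{scope}
A \emph{variety} is a reduced equidimensional quasi-projective scheme over $\bC$. Functors between derived categories are derived, without this being shown in the notation. Thus a variety has \emph{rational singularities} if $\cO_X\cong\pi_*\cO_Y$ for a resolution $\pi\colon Y\to X$. It is then normal and Cohen--Macaulay. Our argument is confined to characteristic zero, and the generator it produces is not explicit.
\end{scope}

\section{Singular recollections}\label{sec:recol}

Let $G$ be an object of a triangulated category $\mathsf T$. As in \cite{BVdB03,Rou08}, put $\langle G\rangle_0=0$, and let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of $G$. Let $\langle G\rangle_{n+1}$ consist of the summands of those $M$ that fit in a triangle $G'\to M\to M'\to G'[1]$ with $G'\in\langle G\rangle_1$ and $M'\in\langle G\rangle_n$. The \textbf{Rouquier dimension} $\dim\mathsf T$ is the least $n$ such that $\mathsf T=\langle G\rangle_{n+1}$ for some $G$. A morphism is a \textbf{$G$-ghost} if it is killed by $\Hom(G[i],-)$ for all $i$. We use the ghost lemma in the following form.

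\begin{lemma}\label{lem:ghost}
If $M\in\langle G\rangle_{n+s}$, then every composite of $s$ $G$-ghosts starting at $M$ factors through an object of $\langle G\rangle_n$.
\end{lemma}

\begin{proof}
Ghosts form an ideal. So we may assume that $s=1$ and that $M$ itself fits in a triangle as above. A ghost out of $M$ vanishes on $G'$, and hence factors through $M'$.
\end{proof}

Now let $X$ be a Noetherian scheme with an ample line bundle. Let $\mathsf L\subseteq \Dqc^b(X)$ be the thick subcategory generated by the possibly infinite direct sums of line bundles, and put $\Dbig(X)=\Dqc^b(X)/\mathsf L$; compare \cite{Orl04}. If $X$ is affine, then $\mathsf L$ consists of the bounded complexes of projective modules.

For $N\in\Dqc^b(X)$ choose a bounded above resolution by sums of line bundles, taking finite sums if $N\in\Db(X)$. Write $N^{(m)}$ for its brutal truncation in degrees $<-m$. This has bounded cohomology, and there are maps $N\to N^{(m)}\to N^{(m+1)}$ with cones in $\mathsf L$. In the coherent case the cones are perfect. In particular, every object of $\Dsg(X)$ is a shift of a coherent sheaf.

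\begin{lemma}\label{lem:homs}
Let $G\in\Db(X)$ and $N\in \Dqc^b(X)$.
\begin{enumerate}
\item We have $\Hom_{\Dbig(X)}(G,N)=\varinjlim_m\Hom(G,N^{(m)})$, and the functor $\Dsg(X)\to\Dbig(X)$ is fully faithful.
\item Suppose $X$ lies over a field $k$, and $k'/k$ is a field extension with $X_{k'}$ Noetherian. Then
\[
\Hom_{\Dbig(X_{k'})}(G_{k'},N_{k'})=\Hom_{\Dbig(X)}(G,N)\otimes_kk' .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Quasi-coherent cohomology on $X$ vanishes in large degrees. Hence for $P\in\mathsf L$ we have $\Hom(P,N^{(m)})=0$ when $m\gg0$. So if $N\to N'$ has cone in $\mathsf L$, then for $m\gg0$ the map $N\to N^{(m)}$ factors uniquely through $N'$. The formula in (1) now follows from the calculus of fractions. For coherent $N$ the same argument applies in $\Dsg(X)$, which gives full faithfulness. Part (2) follows from (1) by flat base change.
\end{proof}

\begin{lemma}\label{lem:annihilator}
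Let $X$ be a quasi-projective scheme over $\bC$. Let $f$ be a section of a line bundle $\cH$ whose non-vanishing locus $X_f$ is regular. Then there is an $a\geq1$ such that $f^a\colon M\otimes\cH^{-a}\to M$ is zero in $\Dsg(X)$ for all $M$.
\end{lemma}

\begin{proof}
By \cite[Theorem 7.38]{Rou08} we have $\Dsg(X)=\langle G\rangle_n$ for some $G$ and $n\geq 1$. As $G|_{X_f}$ is perfect, the map $G\to G^{(m)}$ vanishes on $X_f$ for some $m$. Since
\[
\Hom_{X_f}(G,G^{(m)})=\varinjlim_b\Hom_X(G\otimes\cH^{-b},G^{(m)}),
\]
some power $f^b$ vanishes on $G$ in $\Dsg(X)$. If $f^b$ and $f^c$ vanish on two terms of a triangle, then $f^{b+c}$ vanishes on the third. So $a=bn$ works.
\end{proof}

\section{Traces and nilpotent thickenings}\label{sec:traces}

In this section and the next, the base field is $\bQ$. This matters, because K-theory is compared with Hochschild homology over $\bQ$.

A \textbf{pair} $(\cA,\Phi)$ consists of a small dg category and a bimodule over it. We regard bimodules as functors between derived categories. Isomorphisms and transformations between such functors are always taken in the derived category of bimodules. A \textbf{morphism of pairs} $(\phi,\sigma)\colon(\cA,\Phi)\to(\cB,\Psi)$ consists of a bimodule $\phi\colon D(\cA)\to D(\cB)$ preserving perfect modules and a transformation $\sigma\colon\phi\Phi\to\Psi\phi$. We need two standard properties of Hochschild homology; see \cite[\S7]{PS13} and \cite[\S2]{HSS17}.
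\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} \emph{Functoriality.} A morphism of pairs induces a map $\HH_*(\cA,\Phi)\to\HH_*(\cB,\Psi)$, compatibly with composition. For $\phi=\id$ this is $\HH_*(\cA,\sigma)$. For a dg functor together with a compatible map of bimodules, it is the evident map of Hochschild complexes.
\item\label{T2} \emph{Cyclicity.} Suppose $\phi_0$ and $\phi_1$ preserve perfect modules, and let $\iota\colon\phi_0\to\phi_1$ and $\rho\colon\phi_1\Phi\to\Psi\phi_0$. Then $(\phi_0,\rho\circ\iota\Phi)$ and $(\phi_1,\Psi\iota\circ\rho)$ induce the same map.
\end{enumerate}

\begin{definition}
A morphism of pairs $(\bQ,\id)\to(\cA,\Phi)$ amounts to a perfect module $E$ and a map $g\colon E\to\Phi E$. We write $\tr(g)\in\HH_0(\cA,\Phi)$ for the image of $1$, and call a class of this form \textbf{a trace}.
\end{definition}

Concretely, $\tr(g)$ is the image of $g\in\Hom(E,\Phi E)=\HH_0(\cA,E^\vee\otimes_\bQ\Phi E)$ under the evaluation map of bimodules
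\begin{equation}\label{eq:ev}
E^\vee\otimes_\bQ\Phi E\longrightarrow\Phi .
\end{equation}
A rational multiple of a trace is a trace. By \ref{T1}, morphisms of pairs send traces to traces.

For a quasi-projective scheme $Z$ and $\mathcal F\in\Dqc(Z)$, we abbreviate the pair $(\Perf(Z),-\otimes\mathcal F)$ to $(Z,\mathcal F)$.

Let $\HN$ denote negative cyclic homology over $\bQ$. Let $\Kinf$ be the fibre of the Chern character $\mathrm K(-)_\bQ\to\HN(-)$ on non-connective K-theory. The composite $\mathrm K_0\to\HN_0\to\HH_0$ sends $[E]$ to $\tr(\id_E)$. The deep input to this paper is the following result of Goodwillie \cite{Goo86}. For this formulation see \cite[Theorem B]{LT19} and the paragraph preceding it.

\begin{theorem}[Goodwillie]\label{thm:goodwillie}
The functor $\Kinf$ is a localizing invariant. If $I$ is a nilpotent ideal in a $\bQ$-algebra $A$, then $\Kinf(A)\to\Kinf(A/I)$ is an equivalence.
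\end{theorem}

Localizing invariants satisfy Zariski Mayer--Vietoris, by \cite{TT90}. Hence $\Kinf$ is also invariant under nilpotent thickenings of quasi-projective schemes.

\begin{proposition}\label{prop:nil}
Let $Z$ be quasi-projective over $\bQ$, let $Z_0\subseteq Z$ be defined by a nilpotent ideal, and let $\cL$ be a line bundle on $Z$. Then every class in the kernel of
\[
\HH_0(Z,\cL)\longrightarrow\HH_0(Z_0,\cL|_{Z_0})
\]
is a trace.
\end{proposition}

\begin{proof}
\emph{Step 1: an auxiliary category.} Fix a finite ordered affine cover of $Z$. Given a sheaf $\mathcal R$ of quasi-coherent dg algebras, consider the dg category whose objects are the bounded complexes of vector bundles on $Z$, and whose morphism complexes are the \v Cech complexes of $\mathcal Hom(E,E')\otimes\mathcal R$. For $\mathcal R=\cO_Z$ this is a model $\cA$ of $\Perf(Z)$. For the split square-zero extension $\mathcal R=\cO_Z\oplus\cL[-1]$ it is
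\[
\Lambda=\cA\oplus\Phi[-1],
\]
where $\Phi$ is the bimodule representing $-\otimes\cL$. Define $\cA_0$, $\Phi_0$ and $\Lambda_0$ in the same way on $Z_0$. Restriction gives dg functors compatible with these decompositions.

We claim that $\Kinf(\Lambda)\to\Kinf(\Lambda_0)$ is an equivalence. Let $q\colon T\to Z$ be the total space of $\cL$, and let $\cK=[q^*\cL^{-1}\to\cO_T]$ be the Koszul resolution of the zero section. The degree one term of $\mathcal End(\cK)$ is $q^*\cL$, and the resulting inclusion
\[
\cO_Z\oplus\cL[-1]\longrightarrow q_*\mathcal End(\cK)
\]
is a quasi-isomorphism of sheaves of dg algebras. The complexes $q^*E\otimes\cK$ generate the category of perfect complexes on $T$ supported on the zero section. That category is therefore Morita equivalent to $\Lambda$, compatibly with restriction to $Z_0$. Consequently $\Kinf(\Lambda)$ is the fibre of $\Kinf(T)\to\Kinf(T\smallsetminus Z)$, and the claim follows from Theorem~\ref{thm:goodwillie}.

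\emph{Step 2: a retraction.} We use normalized Hochschild complexes. The chains $m[a_1|\cdots|a_n]$ with $m\in\Phi[-1]$ and $a_i\in\cA$ span a subcomplex of the Hochschild complex of $\Lambda$. Following its inclusion by Connes' operator gives
\[
s\colon\HH_0(\cA,\Phi)=\HH_{-1}(\cA,\Phi[-1])\longrightarrow\HH_{-1}(\Lambda)\xrightarrow{\ B\ }\HN_0(\Lambda).
\]
This map commutes with restriction to $Z_0$.

In the other direction, regard $\Phi$ as a $\Lambda$-bimodule through the augmentation $\Lambda\to\cA$, written $\lambda\mapsto\bar\lambda$. The projection $\partial\colon\Lambda\to\Phi[-1]$ is a derivation. Its Hochschild class is a morphism $\theta\colon\Lambda\to\Phi$ in the derived category of $\Lambda$-bimodules. Thus $\theta$ and the augmentation give morphisms of pairs
\[
(\Lambda,\id)\longrightarrow(\Lambda,\Phi)\longrightarrow(\cA,\Phi).
\]
The induced map $\tau\colon\HH_0(\Lambda)\to\HH_0(\cA,\Phi)$ is the cap product with $\partial$, namely
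\[
\lambda_0[\lambda_1|\cdots|\lambda_n]\longmapsto\pm\,\bar\lambda_0\,\partial(\lambda_1)[\bar\lambda_2|\cdots|\bar\lambda_n].
\]
Now $B(m[a_1|\cdots|a_n])$ is the signed sum of the cyclic rotations of $1[m|a_1|\cdots|a_n]$. As $\partial$ kills $\cA$, only the term with $m$ in first position survives $\tau$. Hence, up to an overall sign, the composite
\begin{equation}\label{eq:retraction}
\HH_0(\cA,\Phi)\xrightarrow{\ s\ }\HN_0(\Lambda)\longrightarrow\HH_0(\Lambda)\xrightarrow{\ \tau\ }\HH_0(\cA,\Phi)
\end{equation}
is the identity.

\emph{Step 3: lifting to K-theory.} Suppose $\beta\in\HH_0(\cA,\Phi)$ vanishes on $Z_0$. Then so does $s(\beta)$. By Step 1, the class $s(\beta)$ is therefore killed by the second map in the exact sequence
\[
\mathrm K_0(\Lambda)_\bQ\longrightarrow\HN_0(\Lambda)\longrightarrow\Kinf_{-1}(\Lambda).
\]
So $s(\beta)$ is a rational multiple of the Chern character of a perfect $\Lambda$-module, and its image in $\HH_0(\Lambda)$ is a trace. Since $\tau$ comes from a morphism of pairs, \eqref{eq:retraction} shows that $\beta$ is a trace.
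\end{proof}

We will need a trace on a smooth scheme rather than on a thickened divisor. The next statement arranges this by moving the thickening into the coefficients.

\begin{proposition}\label{prop:divisor}
Let $W$ be smooth and quasi-projective over $\bQ$, and let $\cL$ be a line bundle on $W$. Let $F$ be an effective Cartier divisor, and put $D=eF$ with $e\geq1$. Then every class in the image of
\[
\HH_0(W,\cL(-F))\longrightarrow\HH_0(W,\cL)\longrightarrow\HH_0(W,\cL\otimes\cO_D)
\]
is a trace.
\end{proposition}

\begin{proof}
Let $j\colon Z\to W$ be the inclusion of the divisor $Z=2D$. Suppose $\beta\in\HH_0(W,\cL)$ comes from $\HH_0(W,\cL(-F))$. The map $\cL(-F)\to\cL$ restricts to zero on $F$, and hence so does $\beta$. By Proposition~\ref{prop:nil} with $Z_0=F$, the class $j^*\beta\in\HH_0(Z,j^*\cL)$ is a trace. It therefore suffices to find a morphism of pairs $(Z,j^*\cL)\to(W,\cL\otimes\cO_D)$ that sends $j^*\beta$ to the image of $\beta$.

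Let $C=[\cO_W(-D)\to\cO_W]$ be the usual resolution of $\cO_D$. On $Z$, the sheaf $\cO_D$ is resolved by $C'=[\cO_D(-D)\to\cO_Z]$. Reducing the second term modulo $D$ gives a chain map
\[
C'\longrightarrow[\cO_D(-D)\xrightarrow{\ 0\ }\cO_D]=\cO_D\otimes j^*C,
\]
and so a morphism $\sigma_0\colon\cO_D\to\cO_D\otimes j^*C$ in $\Db(Z)$. The functor $\phi=j_*(-\otimes\cO_D)$ sends $\Perf(Z)$ into $\Db(W)=\Perf(W)$. By the projection formula, $\sigma_0$ makes it a morphism of pairs
\[
(\phi,\sigma)\colon(Z,j^*\cL)\longrightarrow(W,\cL\otimes C).
\]

We compute the composite of this morphism with $j^*$. Its underlying functor is $\phi_1=-\otimes\cO_D$. Write $\iota\colon\cO_W\to\cO_D$ for the quotient map. Precomposing $j_*\sigma_0$ with the quasi-isomorphism $C\to j_*C'$ gives the chain map $\iota\otimes\id_C\colon C\to\cO_D\otimes C$. The transformation underlying the composite is therefore
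\[
E\otimes\cL\otimes\cO_D\xrightarrow[\cong]{\ \rho\ }E\otimes\cL\otimes C\xrightarrow{\ \iota\ }(E\otimes\cO_D)\otimes\cL\otimes C,
\]
where $\rho$ comes from $\cO_D\cong C$. Apply \ref{T2} with $\phi_0=\id$. It shows that the composite acts on Hochschild homology as the map of coefficients $\cL\to\cL\otimes\cO_D\cong\cL\otimes C$ does, which is what we needed.
\end{proof}

\section{Factoring through projective space}\label{sec:factor}

Let $V$ be smooth and projective over $\bQ$. The derived category of bimodules over $\Perf(V)$ is equivalent to $\Dqc(V\times V)$ \cite[Theorem 8.9]{Toe07}. Under this equivalence $-\otimes\mathcal F$ corresponds to $\Delta_*\mathcal F$, and the source of \eqref{eq:ev} corresponds to an external tensor product. The Hochschild complex of a kernel $\cK$ is, naturally in $\cK$,
\[
h(V,\cK):=R\Gamma(V,\Delta^*\cK).
\]
If $V$ has pure dimension $n$, then $\Delta^!=\Delta^*(-)\otimes\omega_V^{-1}[-n]$. This gives a natural isomorphism
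\begin{equation}\label{eq:duality}
h(V,\cK)\cong\RHom(\Delta_*\cO_V,\cK\otimes p_2^*\omega_V[n]).
\end{equation}

\begin{theorem}\label{thm:factor}
Let $Y$ be smooth and projective of pure dimension $n$ over $\bQ$, and put $\bP=\bP^n_\bQ$. Let $F$ be an effective Cartier divisor on $Y$, and put $D=eF$ with $e\geq1$. Then there are $E_1\in\Perf(Y\times\bP)$ and $E_2\in\Perf(\bP\times Y)$ such that the canonical map $\Delta_*\cO_Y\to\Delta_*\cO_D(F)$ factors through the convolution
\[
E_1\star E_2:=p_{13*}(p_{12}^*E_1\otimes p_{23}^*E_2)\in\Db(Y\times Y).
\]
\end{theorem}

\begin{proof}
Let $u\in H^{-n}h(Y,\Delta_*\omega_Y^{-1})$ correspond under \eqref{eq:duality} to the identity of $\Delta_*\cO_Y$. Put $\mathcal N=\omega_Y^{-1}\otimes\cO_D(F)$. The image $\bar u\in H^{-n}h(Y,\Delta_*\mathcal N)$ of $u$ corresponds to the map that we want to factor.

The fibre of $\Delta^*\Delta_*\omega_\bP\to\omega_\bP$ lies in negative degrees. So $H^nh(\bP,\Delta_*\omega_\bP)$ surjects onto $H^n(\bP,\omega_\bP)\neq0$. Choose a class $v\in H^nh(\bP,\Delta_*\omega_\bP)$ and a map $\lambda\colon h(\bP,\Delta_*\omega_\bP)\to\bQ[-n]$ with $\lambda(v)=1$.

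We apply Proposition~\ref{prop:divisor} to
\[
W=Y\times\bP,\qquad\cL=\omega_Y^{-1}(F)\boxtimes\omega_\bP
\]
and the divisor $F\times\bP$. By the K\"unneth formula, $u\otimes v$ is a class in $\HH_0(W,\omega_Y^{-1}\boxtimes\omega_\bP)$. Hence its image $\bar u\otimes v\in\HH_0(W,\mathcal N\boxtimes\omega_\bP)$ is a trace. By \eqref{eq:ev}, there are perfect complexes $E_1$ and $E_2'$ on $W$ and a morphism
\[
\varepsilon\colon E_1\boxtimes E_2'\longrightarrow\Delta_*\mathcal N\boxtimes\Delta_*\omega_\bP
\]
on $W\times W\cong(Y\times Y)\times(\bP\times\bP)$ such that $\bar u\otimes v$ lies in the image of $H^0h(W,\varepsilon)$.

Let $\Pi\colon\Dqc(W\times W)\to\Dqc(Y\times Y)$ be pullback along the diagonal of $\bP$, followed by pushforward along $\bP$. Then
\[
h(W,-)=h(Y,\Pi(-)),\qquad \Pi(E_1\boxtimes E_2')=E_1\star E_2',
\]
and $\Pi$ sends the target of $\varepsilon$ to $\Delta_*\mathcal N\otimes_\bQ h(\bP,\Delta_*\omega_\bP)$. Composing $\Pi(\varepsilon)$ with $\lambda$ gives a morphism
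\[
b\colon E_1\star E_2'\longrightarrow\Delta_*\mathcal N[-n]
\]
such that $\bar u$ lies in the image of $H^0h(Y,b)$. By \eqref{eq:duality}, this says that $\Delta_*\cO_Y\to\Delta_*\cO_D(F)$ factors through $b\otimes p_2^*\omega_Y[n]$. So we may take for $E_2$ the twist of $E_2'$ by the pullback of $\omega_Y[n]$.
\end{proof}

\section{Generic fibres}\label{sec:fibres}

To use Theorem~\ref{thm:factor} for a complex variety we must spread the variety out over $\bQ$, which raises its dimension. Here we show that the extra cones disappear again on the generic fibre. The argument uses ghost maps between Koszul complexes, as do the lower bounds in \cite{Rou08,BIKO10}.

Fix fields $k\subseteq K=k(t_1,\dots,t_s)\subseteq k'$, with the $t_j$ algebraically independent over $k$. The elements
\[
z_j=t_j\otimes1-1\otimes t_j\in K\otimes_kk'
\]
form a regular sequence with quotient $k'$. Let $X$ be a $k$-scheme with an ample line bundle, such that $X$ and $X_{k'}=X\times_kk'$ are Noetherian. For a bounded complex $N$ of quasi-coherent $\cO_X\otimes_kK$-modules, write $\Kos_j(N)$ for the Koszul complex of $z_1,\dots,z_j$ on $N\otimes_kk'$.

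\begin{lemma}\label{lem:koszul}
For every $G\in\Db(X)$ and $1\leq j\leq s$, the connecting map $\Kos_j(N)\to\Kos_{j-1}(N)[1]$ is a $G_{k'}$-ghost in $\Dbig(X_{k'})$.
\end{lemma}

\begin{proof}
Put $H_j=\bigoplus_i\Hom_{\Dbig(X_{k'})}(G_{k'}[i],\Kos_j(N))$. By Lemma~\ref{lem:homs} we have $H_0=H\otimes_kk'$ for a $K$-vector space $H$. So $H_0$ is free over $K\otimes_kk'$. Assume inductively that $H_{j-1}=H_0/(z_1,\dots,z_{j-1})H_0$. Then $z_j$ is injective on $H_{j-1}$. The long exact sequence shows that the connecting map is a ghost and that $H_j=H_{j-1}/z_jH_{j-1}$.
\end{proof}

\begin{proposition}\label{prop:fibre}
Let $\cX$ be quasi-projective over $k$, let $\cX\to\bA^s_k$ be a morphism, and let $X\to\Spec K$ be its generic fibre. Suppose that
\[
\Dsg(\cX\times_kk')=\langle G\otimes_kk'\rangle_{n+s}
\]
for some $G\in\Db(\cX)$ and $n\geq0$. Then for every $M\in\Db(X)$ we have
\[
M\otimes_Kk'\in\langle G|_X\otimes_Kk'\rangle_n\quad\text{in }\Dsg(X\times_Kk').
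\]
\end{proposition}

\begin{proof}
The scheme $X'=X\times_kk'$ is a localization of $\cX\times_kk'$, so its coherent sheaves extend to $\cX\times_kk'$. Hence $\Dsg(X')=\langle G'\rangle_{n+s}$, where $G'=G|_X\otimes_kk'$. By Lemmas~\ref{lem:ghost} and~\ref{lem:koszul}, the projection
\[
\Kos_s(M)\longrightarrow(M\otimes_kk')[s]
\]
factors in $\Dsg(X')$ through an object of $\langle G'\rangle_n$.

The $z_j$ cut out a regular immersion $i\colon X\times_Kk'\to X'$, so $i^*$ induces a functor on singularity categories. The Koszul differentials vanish after applying $i^*$. Thus the projection becomes a split epimorphism onto $(M\otimes_Kk')[s]$ that factors through an object of $\langle i^*G'\rangle_n$.
\end{proof}

\begin{corollary}\label{cor:sing}
If the singular locus of a variety $X$ has dimension $s\geq0$, then $\dim\Dsg(X)\geq s$.
\end{corollary}

\begin{proof}
Restriction to an open subset does not increase $\dim\Dsg$. So we may assume there is a morphism $t\colon X\to\bA^s$ that is dominant on the singular locus. Suppose $\Dsg(X)=\langle G\rangle_s$. Descend $X$, $t$ and $G$ to a finitely generated field $k\subseteq\bC$, and embed $K$ in $k'=\bC$ over $k$. By Proposition~\ref{prop:fibre} with $n=0$, every coherent sheaf on the generic fibre is perfect. This is impossible, because the generic fibre is singular.
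\end{proof}

\section{Ramified descent}\label{sec:descent}

Rationality enters the proof only through the following structure.

\begin{definition}\label{def:splitting}
Let $X$ be quasi-projective over a field of characteristic zero. A \textbf{ramified splitting of dimension $n$} of $X$ consists of
\begin{enumerate}[label=(\alph*)]
\item a section $f$ of a line bundle $\cH$ on $X$ such that $X_f$ is smooth,
\item a projective morphism $\pi\colon Y\to X$ with $Y$ smooth of pure dimension $n$,
\item an effective Cartier divisor $F$ on $Y$ whose support contains $\pi^{-1}(X\smallsetminus X_f)$, and
\item a retraction $r$ of the canonical map $\cO_X\to\pi_*\cO_Y(F)$ in $\Db(X)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:splitting}
A variety of dimension $d$ with rational singularities has a ramified splitting of dimension $d$.
\end{lemma}

\begin{proof}
We may assume that $X$ is irreducible. Choose a non-zero section $f$ of an ample line bundle that vanishes on the singular locus. Take a projective resolution $\pi_1\colon Y_1\to X$ such that the zero locus of $\pi_1^*f$ is a simple normal crossing divisor with components $D_i$. By Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz04}, there is a finite flat cover $\rho\colon Y\to Y_1$, with $Y$ smooth, such that each $\rho^*D_i$ is twice an effective divisor.

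Let $F$ be the ramification divisor of $\rho$. Its support contains each $\rho^{-1}(D_i)$. Since $\cO_Y(F)$ is the inverse different, the trace of the function field extension maps $\rho_*\cO_Y(F)$ to $\cO_{Y_1}$. Dividing by $\deg\rho$ gives a retraction of $\cO_{Y_1}\to\rho_*\cO_Y(F)$. Now apply $\pi_{1*}$ and use $\pi_{1*}\cO_{Y_1}\cong\cO_X$.
\end{proof}

\begin{proposition}\label{prop:overQ}
Let $\cX$ be a quasi-projective scheme over $\bQ$ with a ramified splitting of dimension $n\geq2$. Then there is a $G\in\Db(\cX)$ with
\[
\Dsg(\cX_\bC)=\langle G_\bC\rangle_{n-1}.
\]
\end{proposition}

\begin{proof}
Let $(f,\pi\colon\cY\to\cX,F,r)$ be the splitting, and put $X=\cX_\bC$. By Lemma~\ref{lem:annihilator}, after replacing $f$ by a power we may assume that it acts as zero on $\Dsg(X)$. Put $C=[\cH^{-1}\xrightarrow{f}\cO_\cX]$. Then for every $M\in\Db(X)$,
\begin{equation}\label{eq:split}
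M\longrightarrow M\otimes C\quad\text{is a split monomorphism in }\Dsg(X).
\end{equation}
We will factor this map through $\langle G_\bC\rangle_{n-1}$.

\emph{Step 1: two functors.} Choose $e$ such that $D=eF$ contains the divisor of $\pi^*f$. This gives a map $\cO_D(F)\to\cO_\cY(F)\otimes\pi^*C$. As $r$ is a retraction, the composite
\begin{equation}\label{eq:toC}
\cO_\cX\longrightarrow\pi_*\cO_D(F)\longrightarrow\pi_*\cO_\cY(F)\otimes C\xrightarrow{\ r\otimes\id\ }C
\end{equation}
is the canonical map.

By resolution of singularities, $\pi$ extends to a morphism $\bar\pi\colon\bar\cY\to\bar\cX$ of projective compactifications with $\bar\cY$ smooth. Since $\pi$ is proper, $\bar\pi^{-1}(\cX)=\cY$. Apply Theorem~\ref{thm:factor} to $\bar\cY$, the closure of $F$, and $e$. Write $\Phi_{E_1}$ and $\Phi_{E_2}$ for the integral transforms defined by the resulting kernels, after base change to $\bC$.

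Let $B$ be the endomorphism algebra of $\bigoplus_{i=0}^n\cO(i)$ on $\bP^n_\bC$. It has global dimension $n$, and there is an equivalence $\Dm(\bP^n_\bC)\simeq D^-(\operatorname{mod}B)$ of finite amplitude \cite{Bei78}. Using it, define
\begin{align*}
\Gamma&=\Phi_{E_1}\circ\bar\pi^*\colon\Dm(\bar\cX_\bC)\longrightarrow D^-(\operatorname{mod}B),\\
L&=(\bar\pi_*\circ\Phi_{E_2})|_X\colon D^-(\operatorname{mod}B)\longrightarrow\Dm(X).
\end{align*}
The functor $L$ has finite amplitude. The functor $\Gamma$ sends perfect complexes to bounded ones, and sends $D^{\leq0}$ into $D^{\leq c}$ for some $c$. Theorem~\ref{thm:factor}, the projection formula and \eqref{eq:toC} give natural transformations
\[
\bar M|_X\xrightarrow{\ a\ }L\Gamma\bar M\xrightarrow{\ b\ }\bar M|_X\otimes C
\]
whose composite is the canonical map. All the data defining $L$ are rational, so $L(B)=G_\bC$ for some $G\in\Db(\cX)$.

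\emph{Step 2: two truncations.} Let $M$ be a coherent sheaf on $X$, and extend it to a coherent sheaf $\bar M$ on $\bar\cX_\bC$. Choose $m$ so large that $\Hom(L\tau^{<-m}\Gamma\bar M,M\otimes C)=0$, and put
\[
Q=\tau^{\geq-m}\Gamma\bar M.
\]
Then $b$ factors as $L\Gamma\bar M\to LQ\xrightarrow{b'}M\otimes C$. So \eqref{eq:split} factors through $b'$ in $\Db(X)$.

Next choose a perfect complex $P$ on $\bar\cX_\bC$ and a map $P\to\bar M$ whose cone $\bar M'$ satisfies $\Gamma\bar M'\in D^{\leq-m-2}$. A sufficiently long piece of a locally free resolution will do. Let $Z$ be the cone of $\Gamma P\to\Gamma\bar M\to Q$. It is bounded, and the octahedral axiom gives a triangle
\[
\Gamma\bar M'\longrightarrow Z\longrightarrow(\tau^{<-m}\Gamma\bar M)[1]\longrightarrow\Gamma\bar M'[1].
\]
Hence $Z\in D^{\leq-m-2}$.

By naturality of $b$, the composite $L\Gamma P\to LQ\xrightarrow{b'}M\otimes C$ factors through the perfect complex $P|_X\otimes C$. It is therefore zero in $\Dsg(X)$, where $b'$ consequently factors through $LQ\to LZ$.

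\emph{Step 3: counting cones.} Represent $Z$ by a bounded complex of finitely generated projective $B$-modules in degrees $\leq-m-2$. Let $Z'$ be its subcomplex in degrees $\geq-m-n$. This has at most $n-1$ non-zero terms, so $Z'\in\langle B\rangle_{n-1}$.

Since $Q\in D^{\geq-m}$ and $B$ has global dimension $n$, the complex $Q$ has a projective resolution in degrees $\geq-m-n$. Hence $\Hom(Q,Z/Z')=0$, and $Q\to Z$ factors through $Z'$. Altogether, the split monomorphism \eqref{eq:split} factors in $\Dsg(X)$ through $LZ'\in\langle G_\bC\rangle_{n-1}$. Thus $M\in\langle G_\bC\rangle_{n-1}$. This finishes the proof, as every object of $\Dsg(X)$ is a shift of a coherent sheaf.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a variety of dimension $d\geq2$ with rational singularities. Then $\dim\Dsg(X)\leq d-2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:splitting}, $X$ has a ramified splitting of dimension $d$. The variety and its splitting descend to a finitely generated subfield of $\bC$. That subfield is a finite extension of a purely transcendental field $K_0=\bQ(t_1,\dots,t_s)$, and we regard the model as a $K_0$-scheme $X_0$. Then $X_0$ has a ramified splitting of dimension $d$, and $X$ is open and closed in $X_0\times_{K_0}\bC$.

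Spread $X_0$ and its splitting out to $\cY\to\cX\to S$, where $S\subseteq\bA^s_\bQ$ is a dense open subset. After shrinking $S$, both $\cY$ and $\cX_f$ are smooth over $S$, and condition (c) of Definition~\ref{def:splitting} holds. The retraction also extends, because morphisms between bounded coherent complexes commute with localization on $S$. So the $\bQ$-scheme $\cX$ has a ramified splitting of dimension $d+s$. Proposition~\ref{prop:overQ} gives a $G\in\Db(\cX)$ with
\[
\Dsg(\cX\times_\bQ\bC)=\langle G_\bC\rangle_{(d-1)+s}.
\]

Complete $t_1,\dots,t_s$ to a transcendence basis of $\bC$ over $\bQ$, and let $k$ be the field generated by the added elements. Then $\bC$ is algebraic over $K=k(t_1,\dots,t_s)$. Apply Proposition~\ref{prop:fibre} to $\cX_k\to\bA^s_k$, with $k'=\bC$. It gives an object $G'$ such that $\langle G'\rangle_{d-1}\subseteq\Dsg(X_0\times_{K_0}\bC)$ contains every complex pulled back from $X_0\times_{K_0}K$.

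Finally, any coherent sheaf on $X_0\times_{K_0}\bC$ is defined over a finite extension of $K$. As the extension is separable, the sheaf is a direct summand of one pulled back from $X_0\times_{K_0}K$. Hence $\Dsg(X_0\times_{K_0}\bC)=\langle G'\rangle_{d-1}$, and restricting to $X$ gives the result.
\end{proof}

\section{Complements}\label{sec:compl}

\subsection{The converse}

A top-degree form with a pole on a resolution yields a non-zero composite of $d-1$ ghosts. The ghosts come from moving a curve that crosses the polar divisor.

\begin{theorem}\label{thm:iff}
A Cohen--Macaulay variety $X$ of dimension $d\geq2$ has rational singularities if and only if $\dim\Dsg(X)\leq d-2$.
\end{theorem}

\begin{proof}
One implication is Theorem~\ref{thm:main}. For the other, suppose that $\Dsg(X)=\langle G\rangle_{d-1}$ and that $X$ does not have rational singularities. We may assume $X$ is affine. Let $\pi\colon Y\to X$ be a resolution. By Grauert--Riemenschneider vanishing and duality, the trace $\pi_*\omega_Y\to\omega_X$ is an inclusion of torsion-free sheaves that is not surjective. So some $\alpha\in H^0(X,\omega_X)$, viewed as a rational section of $\omega_Y$, has a pole along a prime divisor $E\subseteq Y$.

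\emph{Step 1: a generic curve.} Choose rational functions $t_1,\dots,t_{d-1}$ on $Y$ that are regular at the generic point of $E$ and restrict to a transcendence basis of $\bC(E)$. Take them to be zero on the components of $Y$ not containing $E$. After blowing up $Y$ away from the generic point of $E$, they define a morphism $t\colon Y\to(\bP^1)^{d-1}$. Descend all of this, together with $G$, to a finitely generated field $k\subseteq\bC$. Denote the models by $X_0=\Spec R$, $Y_0$ and $E_0$. Put $K=k(t_1,\dots,t_{d-1})$, and choose a $k$-embedding $K\to\bC$, say $t_j\mapsto c_j$.

Let $C_0$ be the generic fibre of $t$ on $Y_0$. It is a regular integral curve over $K$ that contains the generic point of $E_0$. Its function field $\Omega$ is the localization of $R$ at a minimal prime. If $C_0$ were complete, the image of $R$ in $\Omega$ would be algebraic over $K$, which is false. So $C_0=\Spec A$ is affine. It is closed in $Y_0\times_kK$, hence proper over $R\otimes_kK$, and so $A$ is finite over $R\otimes_kK$. Therefore
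\[
M=A\otimes_K\bC
\]
is a finitely generated $R_\bC$-module. It is the coordinate ring of the fibre $C\subseteq Y$ of $t$ over $(c_1,\dots,c_{d-1})$. Near $C$, this fibre is cut out by the regular sequence $z_j=t_j-c_j$.

\emph{Step 2: extending the Koszul class.} Put $A_\bC=A\otimes_k\bC$. In the notation of Section~\ref{sec:fibres} we have $M\cong\Kos_{d-1}(A)$. By Lemmas~\ref{lem:ghost} and~\ref{lem:koszul}, the projection $\gamma\colon M\to A_\bC[d-1]$ is zero in $\Dbig(X)$. So it factors through a bounded complex $P$ of projective $R_\bC$-modules.

Put $M^\vee=\RHom_{R_\bC}(M,R_\bC)$. Since $M^\vee\otimes P\cong\RHom(M,P)$, the class $\gamma$ lifts to $H^{d-1}(M^\vee\otimes_{R_\bC}A_\bC)$. Now $M^\vee$ is a complex of $A_\bC$-modules, so there is an action map $M^\vee\otimes_{R_\bC}A_\bC\to M^\vee$. Applying it to the lift gives a class
\[
\epsilon\in\Ext^{d-1}_{R_\bC}(M,R_\bC).
\]
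The map $R_\bC\to A_\bC$ becomes an isomorphism after the localization $-\otimes_R\Omega$. Hence $\epsilon$ and $\gamma$ agree after this localization, where both equal the Koszul class $[z]$ of the sequence $z_1,\dots,z_{d-1}$.

\emph{Step 3: duality.} Composing $\epsilon$ with $\alpha\colon\cO_X\to\omega_X$ gives an element of
\[
\Ext^{d-1}_X(\pi_*\cO_C,\omega_X)\cong\Ext^{d-1}_Y(\cO_C,\omega_Y)=H^0(C,\omega_Y|_C)\cdot[z].
\]
The first isomorphism is Grothendieck duality, induced by the trace. After the localization $-\otimes_R\Omega$, the morphism $\pi$ becomes an isomorphism and our element becomes $\alpha|_C\cdot[z]$. Thus the rational section $\alpha|_C$ of $\omega_Y|_C$ is regular. As $C\to C_0$ is faithfully flat, $\alpha$ is regular on $C_0$. But $C_0$ and $Y_0$ have the same local ring at the generic point of $E_0$, where $\alpha$ has a pole. This is a contradiction.
\end{proof}

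\subsection{Derived invariance}

\begin{corollary}\label{cor:FM}
Let $X$ be a variety of dimension $d\geq2$ with rational singularities. A variety $X'$ has rational singularities in each of the following cases.
\begin{enumerate}
\item The variety $X'$ is Cohen--Macaulay of dimension at least $d$, and there is an exact functor $\Dsg(X)\to\Dsg(X')$ that is essentially surjective up to direct summands.
\item Both varieties are projective, and there is an equivalence $\Db(X)\simeq\Db(X')$ of Fourier--Mukai type.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1) we have $\dim\Dsg(X')\leq\dim\Dsg(X)\leq\dim X'-2$, so Theorem~\ref{thm:iff} applies. In case (2), a reduced projective Fourier--Mukai partner of a projective equidimensional Cohen--Macaulay scheme is Cohen--Macaulay of the same dimension \cite[Theorem 4.4]{HLS09}. Moreover, the perfect complexes are exactly the homologically finite objects \cite[Proposition 1.11]{Orl06}, so the equivalence preserves them. We are therefore in case (1).
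\end{proof}

\subsection{Hypersurfaces}

For hypersurfaces, Kn\"orrer's construction of adding squares extends the criterion beyond the rational case. We write $\lct$ for the log canonical threshold.

\begin{corollary}\label{cor:hyp}
Let $V$ be a smooth connected affine variety of dimension $d+1\geq3$. Let $X\subseteq V$ be the zero scheme of a function $g$ that is neither zero nor a unit.
\begin{enumerate}
\item If $\lct(g)\leq\frac12$, then $\dim\Dsg(X)=d$.
\item If $\lct(g)>\frac12$ and $X$ does not have rational singularities, then $\dim\Dsg(X)=d-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Consider the Cohen--Macaulay varieties
\[
X_1=\{g+w_1^2=0\}\subseteq V\times\bA^1,\qquad X_2=\{g+w_1^2+w_2^2=0\}\subseteq V\times\bA^2.
\]
Let $i\colon X\to X_1$ be the Cartier divisor $w_1=0$. Differentiating matrix factorizations with respect to $w_1$ shows that $w_1$ acts as zero on $\Dsg(X_1)$. So each $M\in\Dsg(X_1)$ is a summand of $i_*i^*M$, and $\dim\Dsg(X_1)\leq\dim\Dsg(X)$. Likewise $\dim\Dsg(X_2)\leq\dim\Dsg(X_1)$. By Kn\"orrer periodicity \cite[Theorem 2.1]{Orl04} we have $\Dsg(X_2)\simeq\Dsg(X)$, so the three dimensions are equal.

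Through any singular point of $X_2$, the preimage of a general smooth curve in $V$ is a surface singularity of type A, cut out by a regular sequence. Rational singularities deform \cite{Elk78}, so $X_2$ has rational singularities. Hence $\dim\Dsg(X)\leq d$ by Theorem~\ref{thm:main}.

The double cover $X_1$ has rational singularities exactly when $\lct(g)>\frac12$. For reduced $X$ this follows from \cite[Proposition 5.20 and Corollary 5.24]{KM98}. For non-reduced $X$ both conditions fail, since $X_1$ is then not normal. Applying Theorem~\ref{thm:iff} to $X_1$, we find that $\dim\Dsg(X)\leq d-1$ exactly when $\lct(g)>\frac12$. This proves (1). In case (2) the scheme $X$ is reduced, and Theorem~\ref{thm:iff} for $X$ gives $\dim\Dsg(X)\geq d-1$.
\end{proof}

\end{document}
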